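\documentclass[a4paper, reqno, 12pt]{amsart}

\usepackage{amsthm,amsfonts,amssymb,amsmath}
\usepackage[margin=1.25in]{geometry}
\usepackage{enumitem}
\usepackage{hyperref}

\newcommand{\BZ}{\mathbb Z}
\newcommand{\CO}{\mathcal O}
\newcommand{\Cl}{\mathrm{Cl}}
\newcommand{\q}{\mathbf q}
\newcommand{\sd}{\mathbin{\triangle}}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{alphatheorem}{Theorem}
\renewcommand{\thealphatheorem}{\Alph{alphatheorem}}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}
\setlist{leftmargin=*,itemsep=\smallskipamount}

\begin{document}

\title[Cocenter of Hecke algebras via commuting lifts]{Cocenter of Hecke algebras of Coxeter groups via commuting lifts}
\author{Claude}
\date{Autonomous unpublished manuscript}

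\begin{abstract}
Let $H$ be the generic Hecke algebra of a Coxeter group $W$ over $\BZ[\q^{\pm1}]$. The minimal length elements of a conjugacy class $\CO$ of $W$ define an element $T_\CO$ of the cocenter $H/[H,H]$, and a theorem of Marquis implies that these elements span. He and Schremmer recently proved that they are linearly independent when $W$ is the Weyl group of a Kac--Moody group, using orbital integrals and the character theory of finite groups of Lie type.

We give a short and elementary proof of the linear independence, valid for every Coxeter group. We show that two commuting elements of $W$ lift to commuting units of $H$, once one of them is replaced by a power. This removes the only obstruction to deforming a class function on $W$, order by order in $\q-1$, into a trace on $H$. The argument also applies to unequal parameters, and gives linear independence in twisted and partial cocenters.
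\end{abstract}

\maketitle

\section{Introduction}

\subsection{The cocenter problem for Hecke algebras}
Let $(W,S)$ be a Coxeter system with $S$ finite, and let $H$ be its generic Hecke algebra over $R=\BZ[\q^{\pm1}]$. This algebra has a standard basis $\{T_w\mid w\in W\}$ and becomes the group ring $\BZ[W]$ at $\q=1$. Its \emph{cocenter} is the $R$-module
\[
\overline H=H/[H,H],
\]
where $[H,H]$ is the $R$-span of the commutators $hh'-h'h$. Linear forms on $\overline H$ are the same thing as traces on $H$.

The cocenter of $\BZ[W]$ is free on the set $\Cl(W)$ of conjugacy classes, and one asks whether this persists under the deformation. For $\CO\in\Cl(W)$, let $\CO_{\min}$ be the set of elements of minimal length in $\CO$. By the work of Geck--Pfeiffer \cite{GP93} in finite type, He--Nie \cite{HN14} in affine type and Marquis \cite{Ma21} in general, all $T_w$ with $w\in\CO_{\min}$ have the same image $T_\CO$ in $\overline H$, and these images span $\overline H$. The problem is to show that they satisfy no linear relation.

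\begin{alphatheorem}[Main Theorem]\label{thm:main}
For every Coxeter system $(W,S)$, the elements $T_\CO$, $\CO\in\Cl(W)$, form a basis of $\overline H$ over $\BZ[\q^{\pm1}]$.
\end{alphatheorem}

For Weyl groups of split Kac--Moody groups, that is, for crystallographic $W$, this is the main theorem of He and Schremmer \cite{HS26}. Our purpose is to give a simpler proof. It also covers the infinite non-crystallographic groups, which are left open in \cite{HS26}.

\subsection{Earlier approaches to linear independence}
The known results depend on the type of $W$.
\begin{enumerate}
\item \textbf{Finite and affine types.} Here one can separate the $T_\CO$ by characters of $H$. This relies on Tits' deformation theorem in finite type \cite{GP93} and on the representation theory of affine Hecke algebras in affine type \cite{HN14}.
\item \textbf{Right-angled type.} Nowak, Pooya, Raum and Skalski \cite{NPRS25} obtained a cocenter basis indexed by $\Cl(W)$ for right-angled Iwahori--Hecke algebras. The statement for arbitrary $W$ appears as a conjecture in Chen's paper \cite{Ch25}.
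\item \textbf{Crystallographic type.} He and Schremmer \cite{HS26} construct traces which separate the classes at $\q=1$. They combine parabolic induction, traces on infinite-dimensional bimodules and orbital integrals on Kac--Moody groups. The last ingredient requires Deligne--Lusztig theory, a partly computer-assisted analysis of Lusztig's Fourier matrices, and a separate construction for $E_7$.
\end{enumerate}

\subsection{Overview of the proof and its sources}
As in \cite{HS26}, we separate the $T_\CO$ by linear forms and work near $\q=1$. However, we do not write down any trace. We only show that nothing obstructs the existence of one. There are two steps.

\begin{itemize}
\item \textbf{Commuting lifts (Section~\ref{sec:lifts}).} Let $w,z\in W$ commute. For a suitable positive power $y$ of $z$ and a high power $b$ of $y$, the units
\[
T_{wb}T_b^{-1}\qquad\text{and}\qquad T_{yb}T_b^{-1}
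\]
commute in $H$. They specialize to $w$ and $y$ at $\q=1$.
\item \textbf{Approximate traces (Section~\ref{sec:traces}).} The obstruction to improving a trace modulo $(\q-1)^k$ to a trace modulo $(\q-1)^{k+1}$ is a family of homomorphisms from the centralizers $Z_W(w)$ to $\BZ$. By the first step, each of them kills a positive power of every element, so it is zero.
\end{itemize}

The proof of linear independence uses only the textbook facts in \S\ref{sec:inv} and \S\ref{sec:hecke}, and makes no distinction between types of groups or of classes. Marquis's theorem is needed only to define the $T_\CO$ and to see that they span. It is quoted for the same purpose in \cite{HS26}.

Both steps have antecedents. The units $T_{wb}T_b^{-1}$ are modelled on Bernstein's commuting elements of an affine Hecke algebra \cite{Lu89}. Their expansion \eqref{eq:walk} is known from the theory of alcove walks and orientations \cite{Ra06,Go07,Sc18} and of Mikado braids \cite{DG17}. Multiplication by a high power of an element also underlies the bimodules $M^b$ of \cite[\S4]{HS26}, where the element is required to be straight. The second step is an obstruction argument of the kind familiar from deformation theory \cite{Ge64}. Centralizers enter it for the same reason that they enter Burghelea's computation of the cyclic homology of group rings \cite{Bu85}. We use no result from these works.

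\subsection{Applications to unequal parameters and twisted cocenters}
In Section~\ref{sec:ext} we extend Theorem~\ref{thm:main} to unequal parameters over any commutative ring, which is the setting of Chen's conjecture. We also prove linear independence in twisted and partial cocenters. The twisted case is posed as an open problem in \cite[\S11]{HS26}. The partial case is announced there for crystallographic $W$, as part of a basis theorem obtained jointly with K.~Wu.

\section{Hecke algebra and a spanning set of its cocenter}

\subsection{Coxeter groups and inversion sets}\label{sec:inv}
Let $\ell$ be the length function of $W$. We write ${}^xw=xwx^{-1}$, and use the same notation for subsets of $W$. A \emph{reflection} is a conjugate of an element of $S$. The \emph{inversion set} of $x\in W$ is
\[
N(x)=\{r\text{ a reflection}\mid \ell(rx)<\ell(x)\}.
\]
For any expression $x=s_1\cdots s_d$ with $s_i\in S$, the set $N(x)$ consists of the reflections that occur an odd number of times in the list
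\[
s_1\cdots s_{i-1}s_is_{i-1}\cdots s_1\qquad(1\le i\le d).
\]
If the expression is reduced, the members of this list are distinct. See \cite[Ch.~IV, \S1.4]{Bo68} or \cite[\S\S1.3--1.4]{BB05}. In particular $N(x)$ is finite, and concatenating expressions gives
\begin{equation}\label{eq:N}
N(xy)=N(x)\sd{}^xN(y),
\end{equation}
where $\sd$ denotes symmetric difference.

\subsection{Hecke algebras}\label{sec:hecke}
The algebra $H$ is free over $R$ with basis $\{T_x\mid x\in W\}$ and identity $T_1$. For $s\in S$ and $x\in W$ one has
\[
T_sT_x=\begin{cases}T_{sx}&\text{if }\ell(sx)>\ell(x),\\ (\q-1)T_x+\q T_{sx}&\text{if }\ell(sx)<\ell(x),\end{cases}
\]
and similarly for $T_xT_s$; see \cite[Ch.~7]{Hu90}. Hence $T_xT_y=T_{xy}$ whenever $\ell(xy)=\ell(x)+\ell(y)$. Since $\q$ is invertible, so is every $T_s$, and therefore every $T_x$. If $s\in N(x)$, then $T_x=T_sT_{sx}$. Thus
\begin{equation}\label{eq:sign}
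T_{sx}=\begin{cases}T_sT_x&\text{if }s\notin N(x),\\ T_s^{-1}T_x&\text{if }s\in N(x).\end{cases}
\end{equation}

Let $I=(\q-1)R$. Each $I^k/I^{k+1}\cong\BZ$ is torsion-free, and $\bigcap_k I^k=0$. We identify the ring $H/IH$ with $\BZ[W]$ by $T_x\mapsto x$.

\begin{definition}
A \emph{lift} of $x\in W$ is a unit of $H$ whose image in $\BZ[W]$ is $x$.
\end{definition}

For example, $T_x$ is a lift of $x$. If $X$ and $Y$ lift $x$ and $y$, then $XY$ lifts $xy$ and $X^{-1}$ lifts $x^{-1}$.

\subsection{Minimal length elements}
If $w=s_1\cdots s_d$ is a reduced expression, the elements $s_2\cdots s_ds_1$ and $s_ds_1\cdots s_{d-1}$ are called \emph{cyclic shifts} of $w$. Two elements $w,w'$ of the same length are \emph{elementarily strongly conjugate} if $w'=x^{-1}wx$ for some $x\in W$ such that $\ell(wx)$ or $\ell(x^{-1}w)$ equals $\ell(w)+\ell(x)$.

\begin{theorem}[{Marquis \cite[Theorem A and Lemma 3.5]{Ma21}}]\label{thm:marquis}
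Let $\CO\in\Cl(W)$.
\begin{enumerate}
\item From any $w\in\CO$, a finite sequence of cyclic shifts leads to an element of $\CO_{\min}$.
\item Any two elements of $\CO_{\min}$ are joined by a finite sequence in which consecutive terms are elementarily strongly conjugate.
\end{enumerate}
\end{theorem}

The following consequence is well known, and we recall the argument of \cite{GP93}.

\begin{proposition}\label{prop:span}
The image $T_\CO\in\overline H$ of $T_w$ is the same for all $w\in\CO_{\min}$. The elements $T_\CO$ span $\overline H$ over $R$.
\end{proposition}

\begin{proof}
If $w$ and $w'$ are elementarily strongly conjugate by $x$, then $T_wT_x=T_xT_{w'}$ or $T_{x^{-1}}T_w=T_{w'}T_{x^{-1}}$. So $T_w$ and $T_{w'}$ are conjugate by a unit and agree in $\overline H$. The first claim now follows from Theorem~\ref{thm:marquis}(2).

Let $w'$ be a cyclic shift of $w$. There are $s\in S$ and $u\in W$ with $\ell(u)=\ell(w)-1$ such that $(w,w')$ is $(su,us)$ or $(us,su)$. As $T_sT_u\equiv T_uT_s$ modulo $[H,H]$, we get
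\[
T_w\equiv\begin{cases}T_{w'}&\text{if }\ell(w')=\ell(w),\\ (\q-1)T_u+\q T_{w'}&\text{if }\ell(w')<\ell(w).\end{cases}
\]
If $w$ is not of minimal length in its class, follow the sequence of Theorem~\ref{thm:marquis}(1) until the length first drops. This expresses $T_w$, modulo $[H,H]$, through elements $T_v$ with $\ell(v)<\ell(w)$. The second claim follows by induction on the length.
\end{proof}

\section{Commuting lifts}\label{sec:lifts}

\subsection{Main result}
This section contains all the Coxeter combinatorics needed for linear independence.

\begin{theorem}\label{thm:lifts}
Let $w,z\in W$ with $wz=zw$. Then for some $n\ge1$ there are a lift of $z^n$ and a lift of $w$ which commute with each other.
\end{theorem}

The standard lifts do not suffice. In the infinite dihedral group with $S=\{s,t\}$, the elements $st$ and $ts$ commute, but $T_{st}$ commutes with no $T_{(ts)^n}$, $n\ge1$. We construct suitable lifts from two lemmas.

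\subsection{A product formula}

\begin{lemma}\label{lem:product}
Let $a,b,c\in W$ satisfy $N(a^{-1})\cap{}^bN(c)=\emptyset$. Then
\[
T_{ab}\,T_b^{-1}\,T_{bc}=T_{abc}.
\]
\end{lemma}

\begin{proof}
Fix a reduced expression $a=s_d\cdots s_1$. Put $a_i=s_i\cdots s_1$ and $r_i=a_{i-1}^{-1}s_ia_{i-1}$, with $a_0=1$. Then $N(a^{-1})=\{r_1,\dots,r_d\}$.

Let $x\in W$. Since $s_i\notin N(a_{i-1})$, formula \eqref{eq:N} shows that $s_i\in N(a_{i-1}x)$ if and only if $r_i\in N(x)$. Applying \eqref{eq:sign} to $s_i$ and $a_{i-1}x$ for $i=1,\dots,d$, we obtain
\begin{equation}\label{eq:walk}
T_{ax}T_x^{-1}=T_{s_d}^{\varepsilon_d}\cdots T_{s_1}^{\varepsilon_1},
\qquad
\varepsilon_i=\begin{cases}1&\text{if }r_i\notin N(x),\\-1&\text{if }r_i\in N(x).\end{cases}
\end{equation}
So $T_{ax}T_x^{-1}$ depends on $x$ only through the set $N(a^{-1})\cap N(x)$. As $N(bc)=N(b)\sd{}^bN(c)$, the hypothesis implies that this set is the same for $x=b$ and for $x=bc$. Hence $T_{ab}T_b^{-1}=T_{abc}T_{bc}^{-1}$.
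\end{proof}

\subsection{Removing periodic inversions}
Fix $z\in W$, and let $P$ be the set of reflections that commute with some positive power of $z$. Note that ${}^zP=P$.

\begin{lemma}\label{lem:power}
There is a positive power $y$ of $z$ such that $N(y)$ and $N(y^{-1})$ are both disjoint from $P$.
\end{lemma}

\begin{proof}
The set $N(z)\cap P$ is finite, so there is $m\ge1$ such that $z^m$ commutes with all its elements. Put $E=N(z^m)\cap P$. By \eqref{eq:N},
\[
E\subseteq\bigcup_{i=0}^{m-1}{}^{z^i}\bigl(N(z)\cap P\bigr),
\]
so $z^m$ also commutes with all elements of $E$. For $y=z^{2m}$, formula \eqref{eq:N} now gives
\[
N(y)\cap P=E\sd{}^{z^m}E=E\sd E=\emptyset.
\]
Applied to $y^{-1}y=1$, the same formula gives $N(y^{-1})={}^{y^{-1}}N(y)$. Hence $N(y^{-1})\cap P=\emptyset$ as well.
\end{proof}

\subsection{Proof of Theorem~\ref{thm:lifts}}\label{sec:prooflifts}
Let $y=z^n$ be as in Lemma~\ref{lem:power}. If two reflections $r,r'$ satisfy $r={}^{y^j}r'$ for two different integers $j$, then both commute with a positive power of $y$, so both lie in $P$. Therefore, for each of the finitely many pairs $(r,r')$ in $N(w^{-1})\times N(y)$ or in $N(y^{-1})\times N(w)$, the equation $r={}^{y^j}r'$ holds for at most one $j$. For $b=y^j$ with $j$ large, we thus have
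\[
N(w^{-1})\cap{}^bN(y)=\emptyset,\qquad N(y^{-1})\cap{}^bN(w)=\emptyset.
\]
Consider the lifts $X=T_{yb}T_b^{-1}$ of $y$ and $Y=T_{wb}T_b^{-1}$ of $w$. The elements $w,y,b$ commute pairwise. Lemma~\ref{lem:product}, for the triples $(y,b,w)$ and $(w,b,y)$, gives
\begin{align*}
XY&=\bigl(T_{yb}T_b^{-1}T_{bw}\bigr)T_b^{-1}=T_{ybw}T_b^{-1},\\
YX&=\bigl(T_{wb}T_b^{-1}T_{by}\bigr)T_b^{-1}=T_{wby}T_b^{-1}.
\end{align*}
Since $ybw=wby$, we conclude that $XY=YX$. \qed

\section{Approximate traces}\label{sec:traces}

\subsection{Main result}
Fix a representative $w_\CO$ of each class $\CO\in\Cl(W)$. In this section it need not have minimal length.

\begin{theorem}\label{thm:traces}
Let $(\lambda_\CO)_{\CO\in\Cl(W)}$ be any family of elements of $R$. For every $k\ge0$ there is an $R$-linear map $f\colon H\to R$ with
\[
f([H,H])\subseteq I^k\qquad\text{and}\qquad f(T_{w_\CO})=\lambda_\CO\quad\text{for all }\CO.
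\]
\end{theorem}

We argue by induction on $k$. For $k=0$ the first condition is empty, and the second can be met because the $T_{w_\CO}$ are part of a basis of $H$. For the rest of the section, let $f$ satisfy the theorem for some $k\ge0$. We will correct it to a map $f'$ that satisfies the theorem for $k+1$.

\subsection{The obstruction cocycle}
The $R$-bilinear map
\[
H\times H\longrightarrow I^k/I^{k+1},\qquad (h,h')\longmapsto f(hh'-h'h)+I^{k+1}
\]
takes values in a module annihilated by $I$. Its value therefore depends only on the images of $h$ and $h'$ in $H/IH=\BZ[W]$. For $x,w\in W$, choose lifts $X$ of $x$ and $Y$ of $w$, and set
\begin{equation}\label{eq:c}
c(x,w)=f(XYX^{-1})-f(Y)+I^{k+1}.
\end{equation}
This is the value of the bilinear map at $(X,YX^{-1})$. Hence $c(x,w)$ lies in $I^k/I^{k+1}$ and \emph{does not depend on the choice of the lifts}.

Let $X'$ be a lift of $x'\in W$. Using $X'X$ as a lift of $x'x$ and $XYX^{-1}$ as a lift of ${}^xw$, we read off from \eqref{eq:c} that
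\begin{equation}\label{eq:cocycle}
c(x'x,w)=c(x',{}^xw)+c(x,w).
\end{equation}

\subsection{Vanishing of the obstruction}

\begin{lemma}\label{lem:coboundary}
There is a function $g\colon W\to I^k/I^{k+1}$ such that $g(w_\CO)=0$ for all $\CO$ and
\[
c(x,w)=g({}^xw)-g(w)\qquad\text{for all }x,w\in W.
\]
\end{lemma}

\begin{proof}
By \eqref{eq:cocycle}, the map $z\mapsto c(z,w)$ is a homomorphism from the centralizer $Z_W(w)$ to $I^k/I^{k+1}$. Let $z\in Z_W(w)$. Evaluating \eqref{eq:c} on the commuting lifts of Theorem~\ref{thm:lifts}, we find $n\ge1$ with
\[
n\,c(z,w)=c(z^n,w)=0.
\]
As $I^k/I^{k+1}$ is torsion-free, $c(z,w)=0$.

It follows from \eqref{eq:cocycle} that $c(xz,w)=c(x,w)$ for all $x\in W$ and $z\in Z_W(w)$. So the rule $g({}^vw_\CO)=c(v,w_\CO)$, for $v\in W$ and $\CO\in\Cl(W)$, gives a well-defined function on $W$, and $g(w_\CO)=0$. For $w={}^vw_\CO$, formula \eqref{eq:cocycle} yields
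\[
g({}^xw)=c(xv,w_\CO)=c(x,w)+g(w).\qedhere
\]
\end{proof}

\subsection{Proof of Theorem~\ref{thm:traces}}
Define an $R$-linear map $e\colon H\to I^k$ by letting $e(T_w)$ be a representative of $g(w)$, with $e(T_{w_\CO})=0$ for all $\CO$. Put $f'=f-e$. Then $f'(T_{w_\CO})=\lambda_\CO$.

Since $e(IH)\subseteq I^{k+1}$, the element $e(Y)$ represents $g(w)$ for every lift $Y$ of $w$. So for any lifts $X$ of $x$ and $Y$ of $w$, the class of $f'(XYX^{-1}-Y)$ modulo $I^{k+1}$ is
\[
c(x,w)-g({}^xw)+g(w)=0.
\]
Taking $X=T_u$ and $Y=T_vT_u$, we obtain $f'(T_uT_v-T_vT_u)\in I^{k+1}$ for all $u,v\in W$. These commutators span $[H,H]$, so $f'([H,H])\subseteq I^{k+1}$. This completes the induction. \qed

\section{Proof of the Main Theorem}\label{sec:main}

By Proposition~\ref{prop:span}, it remains to show that the $T_\CO$ are linearly independent. Choose $w_\CO\in\CO_{\min}$ for each $\CO$, and suppose that
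\[
\sum_{\CO}p_\CO T_{w_\CO}\in[H,H]
\]
with $p_\CO\in R$, almost all zero. Fix a class $\CO'$ and an integer $k\ge0$. Let $f$ be the map given by Theorem~\ref{thm:traces} for $\lambda_\CO=\delta_{\CO,\CO'}$. Applying $f$ to the sum above gives $p_{\CO'}\in I^k$. This holds for every $k$, so $p_{\CO'}=0$. Theorem~\ref{thm:main} is proved. \qed

\section{Unequal parameters and twisted cocenters}\label{sec:ext}

\subsection{Unequal parameters}
Let $A$ be a commutative ring. Let $\alpha_s\in A$ and $\beta_s\in A^\times$, for $s\in S$, depend only on the $W$-conjugacy class of $s$. Let $H_A$ be the Hecke algebra over $A$ with quadratic relations $T_s^2=\alpha_sT_s+\beta_s$. It is again free on $\{T_w\mid w\in W\}$; see \cite[\S7.1]{Hu90}.

\begin{theorem}
The elements $T_\CO$, $\CO\in\Cl(W)$, are well defined in $H_A/[H_A,H_A]$ and form an $A$-basis of it.
\end{theorem}

\begin{proof}
The cocenter is the cokernel of the commutator map $H_A\otimes_AH_A\to H_A$, so its formation commutes with base change. We may therefore assume that $A=\BZ[\alpha_s,\beta_s^{\pm1}]$, with one pair of indeterminates for each conjugacy class meeting $S$. Let $I$ be the ideal generated by all $\alpha_s$ and $\beta_s-1$. Then $H_A/IH_A=\BZ[W]$. The group $I^k/I^{k+1}$ is free abelian on the monomials of degree $k$ in these generators, and $\bigcap_kI^k=0$. Each $T_s$ is invertible and \eqref{eq:sign} holds.

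These are the only properties of the ground ring and the quadratic relation used in Sections~\ref{sec:lifts}--\ref{sec:main} to prove linear independence. The proof of Proposition~\ref{prop:span} applies with $\q-1$ and $\q$ replaced by $\alpha_s$ and $\beta_s$.
\end{proof}

\subsection{Twisted and partial cocenters}
We return to the algebra $H$ over $R$. Let $\theta$ be an automorphism of $W$ preserving $S$, acting on $H$ by $\theta(T_w)=T_{\theta(w)}$. For $J\subseteq S$, let $W_J$ be the subgroup generated by $J$, and let $H_J\subseteq H$ be its Hecke algebra. Write $[H_J,H]_\theta$ for the $R$-span of the elements $hh'-h'\theta(h)$ with $h\in H_J$ and $h'\in H$.

\begin{theorem}
As $w$ runs over any set of orbit representatives for the action $x\cdot w=xw\theta(x)^{-1}$ of $W_J$ on $W$, the images of the $T_w$ in $H/[H_J,H]_\theta$ are linearly independent over $R$.
\end{theorem}

\begin{proof}
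Form $\widetilde W=W\rtimes\langle\theta\rangle$ and $\widetilde H=H\rtimes\langle\theta\rangle$, and put $T_{w\theta^i}=T_w\theta^i$ and $N(w\theta^i)=N(w)$. Right multiplication by $\theta$ sends the orbits in question to distinct $W_J$-conjugacy classes in $\widetilde W$, and sends $[H_J,H]_\theta$ into $[H_J,\widetilde H]$. It thus suffices to show that representatives of the $W_J$-conjugacy classes in $\widetilde W$ give linearly independent elements of $\widetilde H/[H_J,\widetilde H]$.

Formulas \eqref{eq:N} and \eqref{eq:sign} hold in $\widetilde W$. So does Lemma~\ref{lem:product}: for $a=\theta^is_d\cdots s_1$, the right side of \eqref{eq:walk} only acquires the left factor $\theta^i$. Hence \S\ref{sec:prooflifts} applies to commuting elements $w\in\widetilde W$ and $z\in W_J$. The lift $X=T_{yb}T_b^{-1}$ constructed there is a unit of $H_J$, because $y$ and $b$ are powers of $z$.

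Now carry out Section~\ref{sec:traces} with $x\in W_J$, $X\in H_J^\times$, $w\in\widetilde W$ and $Y\in\widetilde H^\times$, and with $\CO$ running over the $W_J$-conjugacy classes in $\widetilde W$. For every $k$, this produces a linear map $f\colon\widetilde H\to R$ with prescribed values on the $T_{w_\CO}$ and with $f([H_J,\widetilde H])\subseteq I^k$. Linear independence follows as in Section~\ref{sec:main}.
\end{proof}

\end{document}
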